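\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rank}{rank}
\newcommand{\bG}{\mathbf G}
\newcommand{\bZ}{\mathbf Z}
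\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fw}{\mathfrak w}
\newcommand{\der}{\mathrm{der}}
\newcommand{\oL}{\overline{\Lambda}}

\title[Exact multiplicities of symmetric pairs]{Exact multiplicities and reduction to depth zero for symmetric pairs over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G/H$ be a symmetric space over a non-Archimedean local field of odd residue characteristic $p$. Assume that $G$ splits over a tame extension and that $p$ does not divide the order of its Weyl group. For every irreducible smooth representation $\pi$ of $G$ and every tame character $\chi$ of $H$, we compute
\[
\Hom_H(\pi,\chi)
\]
and all higher $\Ext$ groups as the cohomology of an explicit finite complex. Its terms are multiplicity spaces of symmetric pairs of finite groups. For supercuspidal $\pi$, a formula of this kind is due to Hakim and Murnaghan.

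The formula rests on a reduction of the whole representation $C^\infty(G/H,\chi)$ to depth zero on symmetric spaces of twisted Levi subgroups. The reduction preserves compact supports and $L^2$-norms. It follows that the Plancherel decomposition, all relative discrete series and all relatively cuspidal representations come from depth zero.
\end{abstract}

\maketitle

\section{Introduction}

We prove three results, Theorems~\ref{A}, \ref{B} and \ref{C}, in the following setting. Let $F$ be a non-Archimedean local field of any characteristic, with residue characteristic $p$. Let $\bG$ be a connected reductive group over $F$, and $G=\bG(F)$. We assume that
\begin{equation}\tag{$*$}\label{hyp}
\begin{gathered}
p\text{ is odd},\qquad \bG\text{ splits over a tamely ramified extension},\\
p\text{ does not divide the order of the absolute Weyl group of }\bG.
\end{gathered}
\end{equation}
The last condition holds when $p>\rank(\bG)+1$. Let $\theta$ be an involution of $\bG$ and let $H=G^\theta$. Let $\chi$ be a \emph{tame} character of $H$, that is, one which is trivial on $H\cap G_{x,0+}$ for every point $x$ of the building of $G$. Unramified characters are tame.

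A \emph{datum} $\Psi$ is the positive-depth part of an input for Yu's construction. It consists of twisted Levi subgroups $\bG^0\subseteq\dots\subseteq\bG^d=\bG$ and generic characters (Definition~\ref{def:datum}). It cuts out a direct factor $\Rep_\Psi(G)$ of the category of smooth representations, and every irreducible representation lies in such a factor. The factor is known to be equivalent to the category $\Rep_0(G^0)$ of depth-zero representations of $G^0$ \cite{AFMO,DF}. We construct an equivalence $\pi\mapsto\pi^0$, independent of $\theta$ and $\chi$, with the following property.

\begin{introtheorem}[see Theorem~\ref{thm:reduction} below]\label{A}
There are involutions $\theta_1,\dots,\theta_n$ of $\bG^0$ and tame characters $\chi_j$ of $H_j=(G^0)^{\theta_j}$ such that the equivalence takes the $\Psi$-component of $C^\infty(G/H,\chi)$ to the depth-zero component of
\[
\bigoplus_{j=1}^n C^\infty(G^0/H_j,\chi_j).
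\]
The same holds for $C_c^\infty$ and, if $\chi$ is unitary, for the smooth vectors of $L^2$. In particular, for all $\pi\in\Rep_\Psi(G)$ and $i\ge0$,
\[
\Ext^i_H(\pi,\chi)\cong\bigoplus_{j=1}^n\Ext^i_{H_j}(\pi^0,\chi_j).
\]
\end{introtheorem}

The pairs $(\theta_j,\chi_j)$ are explicit. We have $n=0$ unless some conjugate of $\theta$ preserves the groups of $\Psi$ and inverts its wild part. If $\theta$ itself does so, then $j$ runs over
\[
\ker\big(H^1(\langle\theta\rangle,G^0)\to H^1(\langle\theta\rangle,G)\big).
\]
The character $\chi_j$ is a conjugate of $\chi$ multiplied by the character of $H_j$ on one linear form on a Weil representation; see \eqref{eq:chij}.

Our second theorem evaluates the right-hand side. Fix an invariant triangulation of the extended building of $G^0$ as in \S\ref{ss:coh}, and let $\Sigma_j^k$ be the set of its $\theta_j$-fixed $k$-simplices. The group $H_j$ has finitely many orbits on this set.

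\begin{introtheorem}[see Theorem~\ref{thm:formula} below]\label{B}
For every $\pi\in\Rep_\Psi(G)$, the groups $\Ext^i_H(\pi,\chi)$ are the cohomology groups of the finite complex
\[
C^k=\bigoplus_{j=1}^n\ \bigoplus_{\sigma\in H_j\backslash\Sigma_j^k}\Hom_{H_{j,\sigma}}\big((\pi^0)^{G^0_{\sigma,0+}},\chi_j\big),
\]
whose differential is the alternating sum of the restriction maps. In particular,
\[
\Hom_G\big(\pi,C^\infty(G/H,\chi)\big)\cong\ker(C^0\to C^1).
\]
\end{introtheorem}

Each summand is a multiplicity space for a symmetric pair of finite groups, namely $G^0_\sigma/G^0_{\sigma,0+}$ with the involution $\theta_j$.

Our third theorem concerns the discrete and the $L^2$ spectrum. Call $\bG^0$ \emph{$\theta_j$-elliptic} if every split central torus of $\bG^0$ that is inverted by $\theta_j$ is central in $\bG$.

\begin{introtheorem}[see \S\ref{ss:discrete} below]\label{C}
Let $\pi\in\Rep_\Psi(G)$ be irreducible.
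\begin{enumerate}
\item $\pi$ is relatively cuspidal for $(H,\chi)$ if and only if, for some $j$, the group $\bG^0$ is $\theta_j$-elliptic and $\pi^0$ is relatively cuspidal for $(H_j,\chi_j)$.
\item If $\chi$ is unitary, the same statement holds for relative discrete series.
\item If $\chi$ is unitary, then $\pi\mapsto\pi^0$ takes the Plancherel measure class and the multiplicity function of the $\Psi$-component of $L^2(G/H,\chi)$ to those of the depth-zero component of $\bigoplus_jL^2(G^0/H_j,\chi_j)$.
\end{enumerate}
\end{introtheorem}

Relative cuspidality at depth zero is in turn decided by a vanishing condition in the finite complex (Proposition~\ref{prop:cusp}).

Theorem~\ref{A} comes from the following statement about Yu's pro-$p$ groups $J_x$ and their Heisenberg representations $\kappa_x$, where $x$ runs over the building of $G^0$. It is proved in Lemmas~\ref{lem:key} and \ref{lem:line}.

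\begin{proposition}\label{prop:intro}
The space $\Hom_{J_x\cap H}(\kappa_x,\C)$ vanishes unless a $J_x$-conjugate of $\theta$ is compatible with $\Psi$, in the sense of Definition~\ref{def:compatible}. If $\theta$ is compatible with $\Psi$, then this space is a line, and restriction identifies it with a line that does not depend on $x$.
\end{proposition}

\subsection{Background and motivation}

The basic questions about $C^\infty(G/H)$ are which representations occur in it and how often. The multiplicities are finite \cite{Del10}, and Aizenbud and Avni conjectured that they are uniformly bounded \cite{AA}. Our starting point is the paper of Dagan \cite{Dag}. For tame groups over $p$-adic fields with $p>\rank(\bG)+1$, it bounds the multiplicities in terms of the rank and the residue degree. Bounds serve there as a substitute for exact values, for which no general method was available. The proof passes from $\pi$ to a parabolically induced representation, and so can only give an inequality.

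Exact results were known for particular kinds of representations.
\begin{itemize}
\item Hakim and Murnaghan \cite{HM} expressed the multiplicity of a tame supercuspidal representation as a sum of multiplicities for finite symmetric pairs. Theorem~\ref{B} extends this to all representations.
\item Lusztig \cite{Lus} treated Deligne--Lusztig characters of finite groups. Liu and Nie \cite{LN} treated their analogues over finite rings, by a reduction to depth zero.
\item The Steinberg representation was studied through the building by Broussous and Court\`es \cite{BC}, and by Wang and Zou \cite{WZ}.
\end{itemize}

The Plancherel formula reduces $L^2(G/H)$ to relative discrete series \cite{SV,Del18}. Likewise, Kato and Takano \cite{KT} showed that relatively cuspidal representations are the building blocks of the smooth spectrum. These representations are often not supercuspidal. Over $\mathbb R$, relative discrete series were constructed by Flensted-Jensen \cite{FJ}, and Oshima and Matsuki \cite{OM} described all of them. Over $p$-adic fields there are constructions by Murnaghan \cite{Mur}, Smith \cite{Smi} and Matringe \cite{Mat}. We know of no earlier exhaustion theorem for general symmetric spaces. Theorem~\ref{C} is such a theorem, relative to depth zero, in the way that \cite{Fin} is one for groups.

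\subsection{Overview of the method}

We do not use parabolic induction. A representation $V$ of $G$ is recorded by the family of spaces $\Hom_{J_x}(\kappa_x,V)$, with transition maps between nearby points $x$. Such coefficient systems were used by Dat and Fintzen \cite{DF}. We realize all the $\kappa_x$ inside a single Weil representation $\Omega$, attached to the symplectic space $\fg/\fg^0$. The transition maps then become restrictions to subspaces, and the signs of \cite{FKS} need not be computed. Fintzen and Kaletha \cite{FK} use the same symplectic space to explain those signs.

For $V=C^\infty(G/H,\chi)$, Mackey theory writes $\Hom_{J_x}(\kappa_x,V)$ as a product over the $J_x$-orbits in $G/H$. Proposition~\ref{prop:intro} identifies the orbits that contribute. It follows the pattern of \cite[\S5]{HM}, but has no cuspidality or ellipticity hypothesis, and $\theta$ need not fix $x$. The contributing orbits are those that meet a finite union $X^0$ of symmetric spaces of $G^0$. All the lines in Proposition~\ref{prop:intro} come from one linear form on $\Omega$. Hence restriction to $X^0$ commutes with the transition maps, and this gives Theorem~\ref{A}. The case of the symmetric space $(G\times G)/G$ yields the equivalence of categories itself.

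At depth zero, the Schneider--Stuhler resolution expresses $\Ext^i_H(\pi,\chi)$ as the cohomology of a sheaf on the quotient of the building by $H$. This quotient is usually not compact. We move each point $x$ to the midpoint of $[x,\theta x]$ and show that this deformation lifts to the sheaf. What remains is the finite complex of Theorem~\ref{B}.

\subsection{Possible extensions}

Theorem~\ref{B} makes each multiplicity a finite calculation, but we do not give closed formulas for the finite-group multiplicities or for the ranks of the differentials. We also do not classify the depth-zero relative discrete series. For applications to Langlands parameters one would want to compare our equivalence with those of \cite{AFMO,DF}, which we have not done. Wildly ramified $\chi$, and groups that violate \eqref{hyp}, are not covered.

\subsection{Structure of the paper}
\begin{itemize}
\item \S\ref{s:prelim} collects facts on buildings, involutions and Yu's groups.
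\item \S\ref{s:weil} constructs the representations $\kappa_x$ and their transition maps.
\item \S\ref{s:mackey} computes the coefficient system of $C^\infty(G/H,\chi)$.
\item \S\ref{s:finite} treats depth zero.
\item \S\ref{s:main} constructs the equivalence and deduces Theorems~\ref{A}, \ref{B} and \ref{C}.
\end{itemize}

\section{Preliminaries and Notation}\label{s:prelim}

\subsection{Groups, Buildings and Symmetric Spaces}\label{ss:conv}

Hypothesis \eqref{hyp} is in force throughout. For Bruhat--Tits theory we refer to \cite{KP} and \cite[\S\S1--2]{Yu}.
\begin{enumerate}
\item Algebraic groups over $F$ are written in bold, their groups of points in italic, and their Lie algebras in fraktur. We fix a uniformizer $\varpi$, the valuation $\val$ on $\overline F$ with $\val(\varpi)=1$, and a character $\psi$ of $F$ that is trivial on $\varpi\mathcal O_F$ but not on $\mathcal O_F$. Representations are smooth and complex, and need not be admissible. Averaging over a compact group $Q$ is written $e_Q$.

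\item An involution is an $F$-automorphism whose square is the identity. We put $\iota(g)=g\theta(g)^{-1}$ and $g.\theta=\Int_g\circ\theta\circ\Int_g^{-1}=\Int_{\iota(g)}\circ\theta$. For any subgroup $Q$, stable or not, $Q^\theta$ is the group of $\theta$-fixed elements of $Q$.

\item $\cB$ is the extended building of $G$, the product of the reduced building and a Euclidean space. It is a CAT(0) space on which $G\rtimes\langle\theta\rangle$ acts properly and cocompactly. The Moy--Prasad filtrations are $G_{x,t}$ and $\fg_{x,t}$. For $t>0$ we use the Moy--Prasad isomorphisms
\[
G_{x,t}/G_{x,t+}\cong\fg_{x,t}/\fg_{x,t+},\qquad G_{x,t+}/G_{x,2t+}\cong\fg_{x,t+}/\fg_{x,2t+}.
\]
They commute with automorphisms of $\bG$, with tame base change, and with passage to twisted Levi subgroups.

\item\label{it:levi} A twisted Levi subgroup $\mathbf L$ again satisfies \eqref{hyp} \cite[\S2]{Fin}. Its building is identified with a convex subset of $\cB$, which is stable under all automorphisms preserving $\mathbf L$. For $x$ in this subset and $t>0$ we have $L_{x,t}=L\cap G_{x,t}$. Let $\bZ$ be the connected center of $\mathbf L$. The isogeny from $\bZ\times\mathbf L_{\mathrm{sc}}$ to $\mathbf L$ has degree prime to $p$. So $L_{x,t}=Z_t\times L_{\der,x,t}$, and the Lie algebra filtration splits in the same way. Every smooth character of $L$ is trivial on $L_{\der,x,0+}$ \cite[\S3.5]{Kal}, and every smooth character of $Z_{0+}$ extends to $L$.

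\item\label{it:iwahori} Let $x\ne y$ lie in an apartment of a twisted Levi subgroup, possibly $\bG$ itself. The vector $y-x$ is a real cocharacter of the corresponding split torus. It defines opposite parabolic subgroups $MN$ and $MN^-$ of $G$. For $z$ on the line through $x$ and $y$, each pro-$p$ Moy--Prasad group $Q$ at $z$ has an Iwahori factorization
\[
Q=(Q\cap N^-)(Q\cap M)(Q\cap N).
\]
As $z$ moves in the direction $y-x$, the first factor shrinks, the second is constant and the third grows. More precisely, $G_{x,t}\cap N\subseteq G_{y,t+}$ and $G_{y,t}\cap N^-\subseteq G_{x,t+}$. The same holds in $\fg$, and the Moy--Prasad isomorphisms respect the factors and these inclusions. Comparing factors gives
\begin{equation}\label{eq:convex}
e_{G_{x,0+}}\,e_{G_{z,0+}}\,e_{G_{y,0+}}=e_{G_{x,0+}}\,e_{G_{y,0+}}\qquad(z\in[x,y]).
\end{equation}
It also shows that $G_{x,t+}\cap G_{y,t+}$ and $\fg_{x,t+}\cap\fg_{y,t+}$ have the same image in
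\begin{equation}\label{eq:twoMP}
\fg_{x,t+}/\fg_{x,2t+}\times\fg_{y,t+}/\fg_{y,2t+}.
\end{equation}

\item We put $X=G/H$. A point $\xi=gH$ has the involution $\theta_\xi=g.\theta$, and its stabilizer is $G^{\theta_\xi}$. Let $\cL$ be the equivariant line bundle on $X$ whose fiber at the base point is $\chi$. Its space of smooth sections is $C^\infty(X,\cL)=C^\infty(G/H,\chi)=\Ind_H^G\chi$. By Shapiro's lemma,
\begin{equation}\label{eq:shapiro}
\Ext^i_G\big(\pi,C^\infty(X,\cL)\big)=\Ext^i_H(\pi,\chi).
\end{equation}

\item\label{it:center} Let $Z_1$ be the lattice of elements $\lambda(\varpi)$, where $\lambda$ is a central $F$-cocharacter of $\bG$ with $\theta\lambda=-\lambda$. It is cocompact in the center of $G$ modulo $H$. It acts freely on $Q\backslash X$ for every compact subgroup $Q$. An irreducible $\pi$ is \emph{relatively cuspidal} if it embeds in $C^\infty(X,\cL)$ as a space of sections with compact support modulo $Z_1$. For unitary $\chi$, it is a \emph{relative discrete series} if it embeds as a space of sections whose norms are $Z_1$-invariant and square-integrable on $Z_1\backslash X$.
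\end{enumerate}

\subsection{Group Cohomology}\label{ss:coh}

Since $p$ is odd, every element of a pro-$p$ group has a unique square root. Part (1) of the next lemma is the pro-$p$ case of the cohomological description of the fibers of $\iota$ in \cite[\S4.1]{Dag}.

\begin{lemma}\label{lem:coprime}
Let $\theta$ be an involution of a topological group $A$, and let $Q\subseteq A$ be a pro-$p$ subgroup.
\begin{enumerate}
\item If $\iota(g)\in Q\theta(Q)$, then $g\in QA^\theta$.
\item If $Q$ is normal and $\theta$-stable, then $A^\theta\to(A/Q)^\theta$ is onto.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\iota(g)=q_1\theta(q_2)^{-1}$. After replacing $g$ by $q_2^{-1}g$, the element $c=\iota(g)$ lies in $Q$. As $\theta(c)=c^{-1}$, it lies in $Q\cap\theta(Q)$, and $c^{-1/2}g$ is fixed by $\theta$. This proves (1), and (2) is a special case.
\end{proof}

We triangulate $\cB$ as follows. The group $G$ acts on the Euclidean factor through a lattice of translations. Take the product of the Voronoi decomposition of this lattice with the decomposition of the reduced building into facets, and subdivide barycentrically twice. The resulting triangulation $\Sigma$ is invariant under $G\rtimes\langle\theta\rangle$, and the vertices of each simplex have an invariant ordering. The quotient $H\backslash\cB$ is a locally finite simplicial complex, and $\cB^\theta$ is a subcomplex $\Sigma^\theta$. The group $G_{x,0+}$ is constant on each open simplex $\sigma$, and we call it $G_{\sigma,0+}$.

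\begin{lemma}\label{lem:finite}
The sets $H^1(\langle\theta\rangle,G)$ and $H\backslash\Sigma^\theta$ are finite.
\end{lemma}
\begin{proof}
Cohomology classes are $G$-conjugacy classes of elements $\tau$ of order two in the coset $G\theta$ of $G\rtimes\mathbb Z/2$. Each such $\tau$ fixes a simplex. For both claims it is therefore enough to show that $G$ has finitely many orbits on pairs $(\tau,\sigma)$ with $\tau\sigma=\sigma$. There are finitely many orbits of simplices $\sigma$. The stabilizer of $\sigma$ in $G\rtimes\mathbb Z/2$ contains the normal subgroup $G_{\sigma,0+}$ with finite index. If $\tau'=c\tau$ with $c\in G_{\sigma,0+}$, then $\tau'=c^{1/2}\tau c^{-1/2}$.
\end{proof}

\subsection{Yu's Groups}

For an absolute root $\alpha$ we write $H_\alpha=d\alpha^\vee(1)$.

\begin{definition}\label{def:datum}
A \emph{datum} $\Psi$ consists of
\begin{itemize}
\item twisted Levi subgroups $\bG^0\subseteq\dots\subseteq\bG^d=\bG$ and numbers $0<r_0<\dots<r_{d-1}$;
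\item smooth unitary characters $\phi_i$ of $G^i$, for $0\le i\le d$;
\item $\bG^i$-invariant linear forms $\Gamma_i$ on $\fg^i$, for $0\le i<d$.
\end{itemize}
For $i<d$ we require the following. The character $\phi_i$ is trivial on $G^i_{x,r_i+}$ and equals $\psi\circ\Gamma_i$ on $G^i_{x,r_i}/G^i_{x,r_i+}$. We have $\val\Gamma_i(H_\alpha)=-r_i$ for every root $\alpha$ of $\bG^{i+1}$ that is not a root of $\bG^i$. If $\bG^i=\bG^{i+1}$, then $\phi_i=1$ and $\Gamma_i=0$.
\end{definition}

Here $x$ lies in the building of $G^i$. By \S\ref{ss:conv}\eqref{it:levi}, its choice does not matter. Repeated groups have no effect on the objects defined below. We allow them so that two data can be given the same list of depths. Inverting the $\phi_i$ and negating the $\Gamma_i$ gives a datum $\overline\Psi$.

Fix a datum. Let $\bZ^0$ be the connected center of $\bG^0$, and let $\cB^0\subseteq\cB$ be the building of $G^0$. Put $s_i=r_i/2$ and $\phi=\prod_i\phi_i|_{G^0}$. For $x\in\cB^0$ define
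\[
U_x=G^0_{x,0+},\qquad
J_x^+=U_x\,G^1_{x,s_0+}\cdots G^d_{x,s_{d-1}+},\qquad
J_x=U_x\,G^1_{x,s_0}\cdots G^d_{x,s_{d-1}}.
\]
By the \emph{complement} of $\fg^i$ in $\fg$ we mean the sum of the nonzero weight spaces of the connected center of $\bG^i$. We extend $\Gamma_i$ by zero on it. Similarly, $\phi_i|_{G^i_{x,0+}}$ extends to a character $\hat\phi_i$ of $G^i_{x,0+}G_{x,s_i+}$ that is trivial on $G_{x,r_i+}$ and on the part of $G_{x,s_i+}/G_{x,r_i+}$ given by the complement. We obtain a character
\[
\hat\phi_x=\phi_d\prod_{i<d}\hat\phi_i
\]
of $J_x^+$, whose restriction to $U_x$ is $\phi$.

Let $\fw_i$ be the intersection of $\fg^{i+1}$ with the complement of $\fg^i$, and let $\fw=\bigoplus_i\fw_i$. Define
\begin{gather*}
\langle w,w'\rangle=\sum_i\Gamma_i([w_i,w_i']),\\
\Lambda_x=\bigoplus_i(\fw_i\cap\fg_{x,s_i}),\qquad
\Lambda_x^+=\bigoplus_i(\fw_i\cap\fg_{x,s_i+}),\qquad \oL_x=\Lambda_x/\Lambda_x^+.
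\end{gather*}
We use the following known facts. The first two are in \cite[\S\S4, 11]{Yu} and \cite{KY}, and require no ellipticity or genericity condition on $\bG^0$ or $x$.
\begin{enumerate}
\item[(Y1)] The form $\langle\,,\rangle$ is a $G^0$-invariant symplectic form, and $\Lambda_x^+$ is the annihilator of $\Lambda_x$ under $\psi\langle\,,\rangle$. The pro-$p$ group $J_x$ normalizes $J_x^+$ and $\hat\phi_x$. The Moy--Prasad isomorphisms give a surjection $v_x:J_x\to\oL_x$ with kernel $J_x^+$, and
\[
\hat\phi_x([k,k'])=\psi\langle v_x(k),v_x(k')\rangle.
\]
\item[(Y2)] For distinct $x,y\in\cB^0$, the groups $J_x,J_y$ and the lattices $\Lambda_x,\Lambda_y$ have Iwahori factorizations as in \S\ref{ss:conv}\eqref{it:iwahori}, which $v_x$ and $v_y$ respect.
\item[(Y3)] For every Bernstein block of $G$ there are a datum and a point $x\in\cB^0$ such that all irreducible representations in the block contain $\hat\phi_x$. This holds because every block has a Kim--Yu type \cite[Theorem 7.12]{Fin}, and such a type is $\hat\phi_x$-isotypic on $J_x^+$.
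\end{enumerate}

\begin{lemma}\label{lem:two}
Let $x,y\in\cB^0$.
\begin{enumerate}
\item $J_xJ_y\cap G^0=U_xU_y$.
\item $J_x\cap J_y$ and $\Lambda_x\cap\Lambda_y$ have the same image in $\oL_x\times\oL_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $J_x\cap G^0=U_x$, so we may assume that $x\neq y$. By (Y2),
\begin{align*}
J_xJ_y&=(J_x\cap N^-)(J_x\cap M)(J_y\cap N),\\
J_x\cap J_y&=(J_y\cap N^-)(J_x\cap M)(J_x\cap N).
\end{align*}
The torus $\bZ^0$ normalizes $\mathbf N^-$, $\mathbf M$ and $\mathbf N$, and its centralizer is $\bG^0$. So if an element of $N^-MN$ lies in $G^0$, its three factors do too. This gives (1). For (2), decompose $\Lambda_x\cap\Lambda_y$ in the same way. Each factor of $J_x\cap J_y$ has the same image as the corresponding summand.
\end{proof}

\begin{lemma}\label{lem:aut}
Let $\tau$ be an automorphism of $\bG$ that preserves every $\bG^i$. Suppose that $\phi\circ\tau=\phi^{\epsilon}$ on $Z^0_{0+}$, where $\epsilon=\pm1$.
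\begin{enumerate}
\item $\val\big((\Gamma_i\circ\tau-\epsilon\Gamma_i)(H_\alpha)\big)>-r_i$ for every root $\alpha$ of $\bG^{i+1}$.
\item If $\tau=\Int_g$ with $g\in G$, and $\epsilon=1$, then $g\in G^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\mathbf S\subseteq\bZ^0$ be the connected center of $\bG^i\cap\bG^{i+1}_\der$. On $S_{r_i}$, the characters $\phi_j$ with $j<i$ are trivial because of their depth, and those with $j>i$ are trivial by \S\ref{ss:conv}\eqref{it:levi}. So $\phi=\psi\circ\Gamma_i$ there, and $\Gamma_i\circ\tau-\epsilon\Gamma_i$ has depth greater than $-r_i$ on $\mathfrak s$. This form vanishes on $\fg^i_\der$. Over a splitting field, $H_\alpha$ is the sum of an element of $\fg^i_\der$ and an integral element of $\mathfrak s$. The claim follows.

(2) Suppose inductively that $g\in G^{i+1}$. Over $\overline F$, multiply $g$ by an element of $\bG^i$ so that it normalizes a maximal torus of $\bG^i$. It then gives an element of the Weyl group of $\bG^{i+1}$. By (1), this element fixes the leading term of $\Gamma_i$, viewed as a linear form on the coroot lattice modulo $p$. Under \eqref{hyp}, the stabilizer of this form is the Weyl group of $\bG^i$ \cite[Lemma 8.1]{Yu}. Hence $g\in G^i$.
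\end{proof}

\section{Heisenberg Representations on the Building}\label{s:weil}

We now attach a coefficient system on $\cB^0$ to each representation of $G$. Let $\Heis(\fw)$ be the set $\fw\times S^1$ with the product
\[
(w,z)(w',z')=\big(w+w',\,zz'\psi(\tfrac12\langle w,w'\rangle)\big).
\]
Define $\Heis(\oL_x)$ by the same formula.

\subsection{Central coordinates}

We need maps $J_x\to\Heis(\oL_x)$ that are compatible for different $x$ and are respected by involutions.

\begin{lemma}\label{lem:zeta}
One can attach to $\Psi$ functions $\zeta_x:J_x\to S^1$, for $x\in\cB^0$, with the following properties.
\begin{enumerate}
\item $(v_x,\zeta_x):J_x\to\Heis(\oL_x)$ is a homomorphism, and $\zeta_x=\hat\phi_x$ on $J_x^+$.
\item $\zeta_x=\zeta_y$ on $J_x\cap J_y$.
\item $\zeta_x$ depends only on the groups $\bG^i$, the depths $r_i$ and $\phi|_{Z^0_{0+}}$. For $\tau$ and $\epsilon$ as in Lemma~\ref{lem:aut}, we have $\zeta_{\tau x}(\tau k)=\zeta_x(k)^\epsilon$.
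\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1: Base change.}
Let $E/F$ have degree $m$ prime to $p$. Let $\Delta\subseteq\bZ^0(E)$ be the finite group of elements of order prime to $p$. We choose $E$ so that $\Delta$ has no nonzero fixed vector in $\fw\otimes E$. To do so, first make $\bZ^0$ unramified by a totally tamely ramified extension. Then take an unramified extension whose degree is a large power of $2$. If the residue field has $q$ elements and $l=\dim\bZ^0$, then $|\Delta|\ge(q-1)^l$. A fixed nontrivial weight is trivial on only $O(q^{l-1})$ elements of $\Delta$. So all weights of $\fw$ are nontrivial on $\Delta$ once $q$ is large.

Consider the character $z\mapsto\phi_i(N_{E/F}z)^{1/m}$ on the positive-depth $E$-points of the connected center of $\bG^i$, and extend it to $\bG^i(E)$. By \S\ref{ss:conv}\eqref{it:levi}, it agrees with $\phi_i$ on every $G^i_{x,0+}$. With the same $\Gamma_i$ and the additive character $\psi(m^{-1}\operatorname{tr}_{E/F}(\cdot))$, these characters form a datum over $E$. Its maps $v_x$ and $\hat\phi_x$ extend ours. Its character on $\bZ^0(E)_{0+}$ is $(\phi\circ N_{E/F})^{1/m}$, which depends only on $\phi|_{Z^0_{0+}}$. It is enough to construct $\zeta_x$ over $E$ and restrict. We therefore assume that $E=F$.

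\textbf{Step 2: Rigidity.}
The group $\Delta$ fixes $\cB^0$ pointwise. Its fixed subgroup in $G_{x,0+}$ is $U_x$, as one sees on the successive Moy--Prasad quotients. Since $|\Delta|$ is prime to $p$, taking $\Delta$-fixed points preserves surjections of pro-$p$ groups. So a $\Delta$-invariant character of a $\Delta$-stable closed subgroup $Q\subseteq G_{x,0+}$ is determined by its restriction to $Q\cap G^0$. In particular, $\hat\phi_x$ is determined by $\phi|_{Z^0_{0+}}$, and $\hat\phi_x=\hat\phi_y$ on $J_x^+\cap J_y^+$.

\textbf{Step 3: Construction.}
By (Y1), property (1) asks for an extension $\zeta$ of $\hat\phi_x$ such that
\begin{equation}\label{eq:zeta}
\zeta(kk')=\zeta(k)\zeta(k')\,\hat\phi_x([k,k'])^{1/2},
\end{equation}
where the square root is taken among $p$-th roots of unity. The finite $p$-group $J_x/\ker\hat\phi_x$ has nilpotency class at most two. So it is abelian for the product $k*k'=kk'[k,k']^{-1/2}$. Any character of this abelian group that extends $\hat\phi_x$ solves \eqref{eq:zeta}.

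The solutions form a torsor under the character group of $\oL_x$. This is a $p$-group without nontrivial $\Delta$-fixed elements. Hence exactly one solution is $\Delta$-invariant, and we call it $\zeta_x$. Its uniqueness and Step 2 give (3).

For $k,k'\in J_x\cap J_y$, the commutator $[k,k']$ lies in $J_x^+\cap J_y^+$, where $\hat\phi_x=\hat\phi_y$. So $\zeta_x/\zeta_y$ is a $\Delta$-invariant character of $J_x\cap J_y$. It is trivial on $U_x\cap U_y$, and Step 2 gives (2).
\end{proof}

\subsection{The Weil representation}

Let $(\omega,\Omega)$ be the smooth irreducible representation of $\Heis(\fw)$ on which $S^1$ acts by the identity character. It has an invariant inner product. Let $\Omega_x\subseteq\Omega$ be the space fixed by $\Lambda_x^+\times\{1\}$. This is an irreducible representation of $\Heis(\oL_x)$, of dimension $|\oL_x|^{1/2}$. We let $J_x$ act on it by
\[
\kappa_x(k)=\omega\big(v_x(k),\zeta_x(k)\big).
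\]
By the Stone--von Neumann theorem, $\kappa_x$ is the unique irreducible representation of $J_x$ that contains $\hat\phi_x$.

\begin{lemma}\label{lem:weil}
There is a smooth unitary action of $G^0$ on $\Omega$ such that
\[
g\,\omega(w,z)\,g^{-1}=\omega(\Ad(g)w,z),
\]
and such that $U_x$ acts on $\Omega_x$ by $\phi$ for every $x\in\cB^0$.
\end{lemma}
\begin{proof}
Consider the \'etale algebra of endomorphisms of $\fw$ that are scalar on each weight space of $\bZ^0$ over $\overline F$. The symplectic form pairs the weight $\lambda$ with the different weight $-\lambda$. So the centralizer of this algebra in $\Sp(\fw)$ is a product of unitary and general linear groups over finite extensions of $F$. It contains the image of $G^0$. The metaplectic extension of $\Sp(\fw)$ by $S^1$ splits over such groups (\cite[Ch.~3]{MVW}, \cite{Kud}). This gives a smooth unitary action with the first property.

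The group $U_x$ acts trivially on $\oL_x$, so it acts on $\Omega_x$ by a character $c_x$. The metaplectic extension has a character that is $z\mapsto z^2$ on $S^1$ and is trivial on the metaplectic double cover. Let $\delta$ be its pullback to $G^0$. Choose a self-dual $\mathcal O_F$-lattice $\Lambda$ between $\Lambda_x^+$ and $\Lambda_x$. An element $u\in U_x$ preserves $\Lambda$, and $c_x(u)^{-1}u$ fixes the line $\Omega^\Lambda\subseteq\Omega_x$ pointwise. Since $p$ is odd, a lift with this property lies in the double cover \cite[Ch.~2, II.10]{MVW}. Thus $c_x^2=\delta|_{U_x}$.

The abelian group $G^0/\ker\delta$ is finitely generated. So $\delta$ is the product of a character $\delta_p$ of $p$-power order and a character that is trivial on all pro-$p$ subgroups. Then $c_x=\delta_p^{1/2}|_{U_x}$ for all $x$. Twisting the action by $\phi\,\delta_p^{-1/2}$ gives the second property.
\end{proof}

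We fix such an action. By Lemma~\ref{lem:zeta}(3), each $g\in G^0$ maps $\Omega_x$ onto $\Omega_{gx}$, and $g\kappa_x(k)g^{-1}=\kappa_{gx}(gkg^{-1})$. An element $u\in U_x$ acts on $\Omega_x$ as $\kappa_x(u)$.

\subsection{Coefficient systems}

For $x,y\in\cB^0$ write $x\prec y$ if
\[
G_{x,t+}\subseteq G_{y,t+}\subseteq G_{y,t}\subseteq G_{x,t}\qquad\text{for }t\in\{0,s_0,\dots,s_{d-1}\},
\]
and the same inclusions hold in $\fg$. This is true for all $y$ close enough to $x$. It implies that $U_y$ fixes $x$. By compactness, every segment can be subdivided so that consecutive points are related by $\prec$ in one order or the other.

\begin{definition}
A \emph{system} is a family of vector spaces $(R_x)_{x\in\cB^0}$, together with
\begin{itemize}
\item an action of $G^0$ by maps $g:R_x\to R_{gx}$, in which $U_x$ acts trivially on $R_x$;
\item for $x\prec y$, an injection $i_{xy}:R_y\to R_x$ with image $R_x^{U_y}$.
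\end{itemize}
We put $e_{yx}=i_{xy}^{-1}\circ e_{U_y}:R_x\to R_y$. An isomorphism of systems is a family of linear isomorphisms that commute with the maps $g$ and $i_{xy}$, and hence with the maps $e_{yx}$.
\end{definition}

A representation $V$ of $G^0$ gives the system $R^0_x(V)=V^{U_x}$, where the $i_{xy}$ are the inclusions. For a representation $V$ of $G$ we put
\[
R_x(V)=\Hom_{J_x}(\Omega_x,V),
\]
and let $g\in G^0$ act by $f\mapsto g\circ f\circ g^{-1}$.

\begin{lemma}\label{lem:system}
If $x\prec y$, then $\Omega_y\subseteq\Omega_x$, and restriction is an isomorphism $R_x(V)^{U_y}\to R_y(V)$. Taking $i_{xy}$ to be its inverse makes $R(V)$ a system.
\end{lemma}
\begin{proof}
We have $\Lambda_x^+\subseteq\Lambda_y^+\subseteq\Lambda_y\subseteq\Lambda_x$, so $\Omega_y\subseteq\Omega_x$. By Lemmas~\ref{lem:two}(2) and \ref{lem:zeta}(2), the inclusion is equivariant for $J_x\cap J_y$. This group contains $J_x^+$, and its index in $J_x$ is
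\[
[\Lambda_x:\Lambda_y]=\dim\Omega_x/\dim\Omega_y.
\]
As $\Omega_x$ is irreducible, it is induced from the representation $\Omega_y$ of $J_x\cap J_y$. Restriction is therefore a $U_y$-equivariant isomorphism
\[
R_x(V)\to\Hom_{J_x\cap J_y}(\Omega_y,V).
\]
Since $J_y=U_y(J_x\cap J_y)$, the space of $U_y$-invariants on the right is $R_y(V)$.
\end{proof}

\section{Mackey's Decomposition}\label{s:mackey}

\begin{definition}\label{def:compatible}
An involution $\theta$ is \emph{compatible} with $\Psi$ if it preserves every $\bG^i$ and satisfies $\phi\circ\theta=\phi^{-1}$ on $Z^0_{0+}$. We let $X^0\subseteq X$ be the $G^0$-stable set of points $\xi$ for which $\theta_\xi$ is compatible with $\Psi$.
\end{definition}

We will see that $X^0$ is a finite union of symmetric spaces of $G^0$. Fix invariant measures on $X$ and on the orbits in $X^0$. This section proves the following.

\begin{proposition}\label{prop:main}
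There are a $G^0$-equivariant line bundle $\cL^0$ on $X^0$, whose fibers are tame characters of the stabilizers, and an isomorphism of systems
\[
R\big(C^\infty(X,\cL)\big)\to R^0\big(C^\infty(X^0,\cL^0)\big),\qquad f\mapsto f^0.
\]
For $f\in R_x(C^\infty(X,\cL))$, $\xi\in X^0$ and a unit vector $v\in\Omega_x$, the following hold.
\begin{enumerate}
\item $f(v)$ vanishes outside $J_xX^0$. It vanishes on $J_x\xi$ if and only if $f^0$ vanishes on $U_x\xi$.
\item If $\chi$ is unitary, then for a $G^0$-invariant norm on $\cL^0$, independent of $x$,
\[
\int_{J_x\xi}|f(v)|^2=\int_{U_x\xi}|f^0|^2.
\]
\end{enumerate}
\end{proposition}

Three lemmas are needed. They determine the contributing orbits, parametrize them, and compute their contributions.

\subsection{The contributing orbits}

\begin{lemma}\label{lem:key}
Let $\theta$ be an involution of $\bG$ and let $x\in\cB^0$. If $\hat\phi_x$ is trivial on $(J_x^+)^\theta$, then $k.\theta$ is compatible with $\Psi$ for some $k\in J_x$.
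\end{lemma}
\begin{proof}
We use induction on $d$. If $d=0$, apply the hypothesis to $z\theta(z)$ for $z\in Z^0_{0+}$.

Let $d>0$, and put $\bG'=\bG^{d-1}$, $r=r_{d-1}$, $s=r/2$, $\Gamma=\Gamma_{d-1}$ and $\fw'=\fw_{d-1}$. It is enough to find $k\in G_{x,s}$ such that $k.\theta$ preserves $\bG'$. Indeed, $k.\theta$ again satisfies the hypothesis, by (Y1). We can then apply the induction hypothesis to the datum for $\bG'$ whose last character is $\phi_{d-1}\phi_d$. We may assume that $\bG'\ne\bG$.

Let $\fp=\fg'_{x,r}\oplus\fw'_{x,s+}$, and let $P\subseteq G_{x,s+}$ be the preimage of $\fp/\fg_{x,r+}$. On $P$ the characters $\hat\phi_i$ with $i<d-1$ are trivial, and $\hat\phi_{d-1}=\psi\circ\Gamma$. The character $\phi_d$ is trivial on $P\cap G_\der$. Intersecting everything with the derived group, we may assume that $\bG$ is semisimple and that $\psi\circ\Gamma$ is trivial on $P^\theta$.

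\textbf{Step 1: An element negated by $\theta$.}
Take $y=\theta x$ and $t=s$ in \eqref{eq:twoMP}. The involution acts on that product by exchanging the factors. By Lemma~\ref{lem:coprime}(2), the $\theta$-fixed elements of $G_{x,s+}$ and of $\fg_{x,s+}$ have the same image in it. Hence $\psi\circ\Gamma$ is trivial on $\fp\cap\fg^\theta$.

Identify $\fg^*$ with $\fg$ by the invariant form for which the short coroots of each simple factor have square length $2$. This form is preserved by all automorphisms. Under \eqref{hyp} it is perfect on the Chevalley lattice, so it matches the Moy--Prasad filtrations (compare \cite[Proposition 4.1]{AR}). Now $\Gamma$ is central in $\fg'$, and $\val\alpha(\Gamma)=-r$ for the roots $\alpha$ in $\fw'$. By Pontryagin duality, $\Gamma\in\fp^\perp+(\fg^\theta)^\perp$. So there is an element
\[
Y\in\Gamma+\fg'_{x,(-r)+}+\fw'_{x,-s}\qquad\text{with}\qquad\theta Y=-Y.
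\]

\textbf{Step 2: Moving $Y$ into $\fg'$.}
This is the approximation argument of \cite[Lemma 8.6]{Yu}. For $Y'\in\Gamma+\fg'_{x,(-r)+}$ and every $t$,
\begin{equation}\label{eq:slope}
\ad(Y'):\fw'_{x,t}\to\fw'_{x,t-r}\quad\text{is bijective.}
\end{equation}
Write $Y=Y'+w$, with $Y'$ of this form and $w\in\fw'_{x,t-r}$ for some $t\ge s$. Choose $u\in\fw'_{x,t}$ with $[u,Y']=-w$, and lift it to $g\in G_{x,t}$. Then $\Ad(g)Y\equiv Y'$ modulo $\fg_{x,(t-r)+}$. The jumps of the filtration are discrete, so repeating this step converges. We obtain $k\in G_{x,s}$ with $\Ad(k)Y\in\Gamma+\fg'_{x,(-r)+}$. Replace $Y$ by $\Ad(k)Y$ and $\theta$ by $k.\theta$.

\textbf{Step 3: $Y$ determines $\bG'$.}
The operator $\ad(Y)$ preserves $\fg'$ and $\fw'$. By \eqref{eq:slope}, its eigenvalues on $\fw'$ have valuation $-r$. On $\fg'$ it equals $\ad(Y-\Gamma)$, whose eigenvalues have valuation greater than $-r$. Since $\theta$ conjugates $\ad(Y)$ to its negative, it preserves $\fg'$. The normalizer of $\fg'$ in $\fg$ is $\fg'$, because $\ad(\Gamma)$ is invertible on $\fw'$. So $\bG'$ is the identity component of the stabilizer of $\fg'$, and $\theta$ preserves it.
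\end{proof}

\begin{lemma}\label{lem:orbits}
Let $\xi\in X^0$, and write $\theta=\theta_\xi$.
\begin{enumerate}
\item The map $g\xi\mapsto\iota(g)$ identifies $G^0\backslash X^0$ with the finite set
\[
\ker\big(H^1(\langle\theta\rangle,G^0)\to H^1(\langle\theta\rangle,G)\big).
\]
\item $J_x\xi\cap X^0=U_x\xi$ for every $x\in\cB^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\theta_{g\xi}=\Int_{\iota(g)}\circ\theta$. By Lemma~\ref{lem:aut}(2), $g\xi\in X^0$ if and only if $\iota(g)\in G^0$. The map $g\xi\mapsto\iota(g)$ is injective, and it takes translation to twisted conjugation. Together with Lemma~\ref{lem:finite} for $G^0$, this gives (1).

If $k\in J_x$ and $k\xi\in X^0$, then $\iota(k)\in J_xJ_{\theta x}\cap G^0=U_x\theta(U_x)$, by Lemma~\ref{lem:two}(1). By Lemma~\ref{lem:coprime}(1), $k\in U_xG^\theta$. This gives (2).
\end{proof}

\subsection{The contribution of one orbit}

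Let $\theta$ be compatible with $\Psi$. It preserves $\fw$, but $\fw^\theta$ is only approximately Lagrangian. We correct it as follows. Define an operator $a$ on $\fw$ by
\[
\langle aw,w'\rangle=\tfrac12\big(\langle w,w'\rangle-\langle\theta w,\theta w'\rangle\big).
\]
It is self-adjoint and commutes with $G^0$. By Lemma~\ref{lem:aut}(1), it acts on each root space by a scalar congruent to $1$. So the binomial series defines $a^{1/2}$, which preserves every $\Lambda_x$ and acts trivially on $\oL_x$. The symplectic form $\langle aw,w'\rangle$ is negated by $\theta$, so $\fw^\theta$ is Lagrangian for it. Hence
\[
\fl_\theta=a^{1/2}\fw^\theta
\]
is Lagrangian for $\langle\,,\rangle$. Let $D_\theta$ be the line of linear forms on $\Omega$ that are invariant under $\fl_\theta\times\{1\}$. For $g\in G^0$ we have $g\fl_\theta=\fl_{g.\theta}$, and therefore $gD_\theta=D_{g.\theta}$.

\begin{lemma}\label{lem:line}
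For every $x\in\cB^0$, restriction is an isomorphism $D_\theta\to\Hom_{J_x^\theta}(\Omega_x,\C)$.
\end{lemma}
\begin{proof}
Let $k\in J_x^\theta\subseteq J_x\cap J_{\theta x}$. By Lemma~\ref{lem:zeta},
\[
\zeta_x(k)=\zeta_{\theta x}(k)=\zeta_{\theta x}(\theta k)=\zeta_x(k)^{-1}.
\]
The values of $\zeta_x$ have $p$-power order, so $\zeta_x(k)=1$.

Apply Lemma~\ref{lem:two}(2) to $x$ and $\theta x$, and take $\theta$-fixed points using Lemma~\ref{lem:coprime}(2). We find that $v_x(J_x^\theta)$ is the image of $\Lambda_x\cap\fw^\theta$ in $\oL_x$. This is also the image of $\Lambda_x\cap\fl_\theta$. It is Lagrangian in $\oL_x$, because the annihilator of $\Lambda_x\cap\fl_\theta$ is $\Lambda_x^++\fl_\theta$. So $\Hom_{J_x^\theta}(\Omega_x,\C)$ is a line, and $D_\theta$ restricts into it.

To see that the restriction is nonzero, realize $\Omega$ by compact induction from $\fl_\theta\times S^1$. Then $D_\theta$ is spanned by evaluation at the identity. There is a $\Lambda_x^+$-fixed function, supported on $(\fl_\theta+\Lambda_x^+)\times S^1$, whose value at the identity is $1$.
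\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

Define $\cL^0$ by
\[
\cL^0_\xi=D_{\theta_\xi}\otimes\cL_\xi.
\]
The group $U_x^{\theta_\xi}$ acts trivially on the first factor by Lemma~\ref{lem:line}, and on the second because $\chi$ is tame. So the fibers are tame characters.

An element $f\in R_x(C^\infty(X,\cL))$ is the same as a $J_x$-equivariant family of linear maps $f_\xi:\Omega_x\to\cL_\xi$, given by $f_\xi(v)=f(v)(\xi)$. Such a family is freely specified by choosing, for one point $\xi$ in each $J_x$-orbit, an element of
\[
\Hom_{J_x^{\theta_\xi}}(\Omega_x,\C)\otimes\cL_\xi.
\]
By Lemma~\ref{lem:key}, this space is zero unless the orbit meets $X^0$. For $\xi\in X^0$, Lemma~\ref{lem:line} gives a unique $f^0(\xi)\in\cL^0_\xi$ whose restriction to $\Omega_x$ is $f_\xi$. By Lemma~\ref{lem:orbits}(2), the map $f\mapsto f^0$ is a bijection onto the $U_x$-invariant sections of $\cL^0$. It satisfies (1), since $\Omega_x$ is irreducible.

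The map commutes with the action of $G^0$ by construction. Let $x\prec y$ and $f=i_{xy}f'$. Then $f'_\xi$ is the restriction of $f_\xi$ to $\Omega_y$, so it is also the restriction of $f^0(\xi)$. Hence $(f')^0=f^0$, and we have an isomorphism of systems.

Now let $\chi$ be unitary. By Schur's lemma, $\int_{J_x\xi}|f(v)|^2$ does not depend on the unit vector $v$. So for each $x$ there is a unique norm $|\cdot|_x$ on $\cL^0_\xi$ such that
\[
\int_{J_x\xi}|f(v)|^2=\operatorname{vol}(U_x\xi)\,|f^0(\xi)|_x^2.
\]
For $g\in G^0$ and $l\in\cL^0_\xi$ we have $|gl|_{gx}=|l|_x$. It remains to show that $|\cdot|_x$ does not depend on $x$, and it suffices to compare points $x\prec y$.

Take a nonzero $f'\in R_y(C^\infty(X,\cL))$ supported on $J_y\xi$, and put $f=i_{xy}f'$. Both have the same image $f^0$, which is $U_y$-invariant and supported on $U_y\xi$. For a unit vector $v\in\Omega_y$ we have $f(v)=f'(v)$. Computing the norm of this section in two ways gives
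\[
\operatorname{vol}(U_y\xi)\,|f^0(\xi)|_y^2=\int_{U_y\xi}|f^0|_x^2=\operatorname{vol}(U_y\xi)\,|f^0(\xi)|_x^2.
\]
The last equality holds because $U_y$ fixes $x$. This proves (2).\qed

\section{The Finite Complex at Depth Zero}\label{s:finite}

The results of this section will be applied to $G^0$. To lighten the notation we take $G^0=G$, so that $U_x=G_{x,0+}$. We write $U_\sigma=G_{\sigma,0+}$ and $e_x=e_{U_x}$. Let $V$ be a depth-zero representation, meaning that $V=\sum_xV^{U_x}$.

For an $H$-stable subcomplex $\Sigma'\subseteq\Sigma$, let $C^k(\Sigma',V)$ be the space of families $(\ell_\sigma)$, indexed by the $k$-simplices of $\Sigma'$, such that $\ell_\sigma$ is a linear form on $V^{U_\sigma}$ and $\ell_{h\sigma}(hv)=\chi(h)\ell_\sigma(v)$ for $h\in H$. Thus
\[
C^k(\Sigma',V)\cong\prod_\sigma\Hom_{H_\sigma}(V^{U_\sigma},\chi),
\]
where $\sigma$ runs over the $H$-orbits of $k$-simplices. If $\tau$ has faces $\tau_0,\dots,\tau_{k+1}$, put
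\[
(d\ell)_\tau=\sum_i(-1)^i\,\ell_{\tau_i}|_{V^{U_\tau}}.
\]

\begin{proposition}\label{prop:finite}
We have $\Ext^i_H(V,\chi)\cong H^i\big(C^\bullet(\Sigma^\theta,V)\big)$ for all $i$. In degree zero the isomorphism is given by restriction of linear forms.
\end{proposition}

By Lemma~\ref{lem:finite}, this complex has finitely many summands. By Lemma~\ref{lem:coprime}(2), the image of $H_\sigma$ in the finite group $G_\sigma/U_\sigma$ is the whole $\theta$-fixed subgroup.

\subsection{Retraction to the fixed points}

For $x\in\cB$ and $0\le t\le\frac12$, let $x_t$ be the point at fraction $t$ of the geodesic from $x$ to $\theta x$. The map $(x,t)\mapsto x_t$ is continuous and $H$-equivariant, and $x_{1/2}\in\cB^\theta$. We need an exact form of the wavefront lemma of \cite{EM,SV}.

\begin{lemma}\label{lem:wave}
If $y=x_t$, then $U_y=U_y^\theta\,(U_y\cap U_x)$. Hence $e_yv=e_{U_y^\theta}v$ for all $v\in V^{U_x}$.
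\end{lemma}
\begin{proof}
We may assume that $x\ne\theta x$. The points $x,y,\theta y,\theta x$ lie on a segment in this order. Let $N^-,M,N$ be attached to the vector $\theta x-x$, and put $Q=U_x\cap U_y$. Then $Q$ contains $U_y\cap N^-$ and $U_y\cap M$. The group $\theta(Q)=U_{\theta x}\cap U_{\theta y}$ contains $U_{\theta y}\cap N$. For $u\in U_y$ we get
\[
\iota(u)\in U_yU_{\theta y}=(U_y\cap N^-)(U_y\cap M)(U_{\theta y}\cap N)\subseteq Q\theta(Q).
\]
By Lemma~\ref{lem:coprime}(1), $U_y=QU_y^\theta$. Taking inverses proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
The cellular chain complex of the reduced building with coefficients $V^{U_\sigma}$ is a resolution of $V$; see \cite{SS} and \cite[Theorem 2.4]{MS}. Multiplying by a Euclidean space and subdividing do not change its homology. So the chain complex on $\Sigma$ is also a resolution. Its terms are projective over $H$, because the stabilizers $H_\sigma$ are compact and open. Therefore
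\[
\Ext^i_H(V,\chi)=H^i\big(C^\bullet(\Sigma,V)\big).
\]

Let $Y=H\backslash\cB$ and $Y_0=H\backslash\cB^\theta$. Let $\cF$ be the sheaf on $Y$ that is constant on open simplices, has stalk $\Hom_{H_x}(V^{U_x},\chi)$ at the image of $x$, and has restriction of forms as its maps to nearby stalks. The complexes $C^\bullet(\Sigma,V)$ and $C^\bullet(\Sigma^\theta,V)$ are the simplicial cochain complexes of $\cF$ on $Y$ and on $Y_0$. We must show that the restriction $H^*(Y,\cF)\to H^*(Y_0,\cF)$ is an isomorphism.

Let $\rho:Y\times[0,\frac12]\to Y$ be induced by $(x,t)\mapsto x_t$, and let $\mathrm{pr}$ be the projection to $Y$. We define $\beta:\rho^*\cF\to\mathrm{pr}^*\cF$ on stalks. At $(x,t)$, with $y=x_t$, it is
\[
\Hom_{H_y}(V^{U_y},\chi)\to\Hom_{H_x}(V^{U_x},\chi),\qquad\ell\mapsto\ell\circ e_y.
\]
This makes sense because $H_x\subseteq H_y$.

To see that $\beta$ is a map of sheaves, take $(x',t')$ close to $(x,t)$ and put $y'=x'_{t'}$. We need $\ell(e_{y'}v)=\ell(e_yv)$ for $v\in V^{U_{x'}}$. Since $y'$ is close to $y$, the group $U_{y'}$ contains $U_y$ and fixes $y$. So $K=U_{y'}^\theta$ lies in $H_y$ and normalizes $U_y$. By Lemma~\ref{lem:wave},
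\[
e_{y'}v=e_ye_{y'}v=e_ye_Kv=e_Ke_yv.
\]
As $\chi$ is trivial on $K$, applying $\ell$ gives the required identity.

For $c\in H^*(Y,\cF)$, consider the class $\beta(\rho^*c)$ in $H^*(Y\times[0,\frac12],\mathrm{pr}^*\cF)$. Its restrictions to the two ends of the interval agree, because $\mathrm{pr}^*$ is an isomorphism on cohomology. At $t=0$ the restriction is $c$. At $t=\frac12$ it is $b(c|_{Y_0})$, where
\[
b:H^*(Y_0,\cF)\to H^*(Y,\cF)
\]
is induced by $x\mapsto x_{1/2}$ and $\beta$. So $b$ is a left inverse of the restriction map. Over $Y_0$ we have $x_{1/2}=x$ and $\beta$ is the identity, so $b$ is also a right inverse.
\end{proof}

\subsection{Relative cuspidality}

Write $\bar x$ for the image of $x$ in the reduced building. The group $U_x$ depends only on $\bar x$.

\begin{proposition}\label{prop:cusp}
Let $V$ be admissible of depth zero, and let $\ell\in\Hom_H(V,\chi)$. The following are equivalent.
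\begin{enumerate}
\item Every function $g\mapsto\ell(gv)$ has compact support modulo $HZ_1$.
\item $\ell$ vanishes on $V^{U_x}$ whenever $\theta\bar x\ne\bar x$.
\item For every vertex $\sigma$ of $\Sigma^\theta$, the form $\ell|_{V^{U_\sigma}}$ vanishes on $V^{U_x}$ for all $x$ in the open star of $\sigma$ with $\theta\bar x\ne\bar x$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:wave},
\begin{equation}\label{eq:propagate}
\ell(v)=\ell(e_{x_t}v)\qquad(v\in V^{U_x}).
\end{equation}
Taking $t$ slightly less than $\frac12$ shows that (3) implies (2). The converse is clear.

Assume (2), and let $v\in V^{U_x}$. If $\ell(gv)\ne0$, then $gx$ lies in the set $\{z:\theta\bar z=\bar z\}$. The group $HZ_1$ acts cocompactly on this set, by Lemma~\ref{lem:finite}. Since $G$ acts properly on $\cB$, (1) follows.

Now suppose that (2) fails at $x$. We work in the reduced building, where \eqref{eq:propagate} also holds. Extend the segment from $x_{1/2}$ to $x$ to a ray. The union of this ray with its image under $\theta$ is a local geodesic, hence a geodesic line. Call a point $y$ of the ray generic if $U_z$ is constant for $z$ on the line near $y$. The other points form a discrete set.

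At a non-generic point $z$, the groups $U_{z^\pm}/U_z$ of the nearby points $z^\pm$ on either side are unipotent radicals of opposite parabolic subgroups of $G_{z,0}/U_z$. By \cite{HL}, averaging is a bijection between the invariants of two such subgroups. Together with \eqref{eq:convex}, this shows that $e_y:V^{U_{y'}}\to V^{U_y}$ is bijective for all generic $y$ and $y'$.

Choose a generic $y$ between $x$ and $x_{1/2}$. By \eqref{eq:propagate}, $\ell$ is nonzero on $V^{U_y}$. By \eqref{eq:propagate} again, it is nonzero on $V^{U_{y'}}$ for generic points $y'$ arbitrarily far along the ray. Write $y'=gc$ with $c$ in a fixed closed alcove. Then $\ell(gV_1)\neq0$, where $V_1$ is the finite-dimensional sum of the spaces $V^{U_c}$. If (1) held, these $g$ would be bounded modulo $HZ_1$, and the distance from $y'$ to $\theta y'$ would be bounded. This distance tends to infinity, so (1) fails.
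\end{proof}

\section{Proof of Main Results}\label{s:main}

\subsection{The equivalence of categories}

Let $\Irr_\Psi$ be the set of irreducible representations of $G$ that contain some $\hat\phi_x$, or equivalently satisfy $R_x(\pi)\ne0$ for some $x$. Let $\Rep_\Psi(G)$ consist of the representations whose irreducible subquotients all lie in $\Irr_\Psi$. By (Y3), every irreducible representation lies in some $\Irr_\Psi$.

The existence of an equivalence as below is due to \cite{AFMO,DF}. We give a proof because we need one that is described by our systems. Subscripts $\Psi$ and $0$ denote the components of a representation in $\Rep_\Psi(G)$ and $\Rep_0(G^0)$.

\begin{theorem}\label{thm:equiv}
The category $\Rep_\Psi(G)$ is a direct factor of the category of smooth representations. There is an equivalence
\[
\Rep_\Psi(G)\to\Rep_0(G^0),\qquad V\mapsto V^0,
\]
with natural isomorphisms of systems $R(V)\cong R^0(V^0)$. For representations $V$ of $G$ and $V'$ of $G^0$, every isomorphism of systems $R(V)\cong R^0(V')$ comes from an isomorphism $(V_\Psi)^0\cong V'_0$.
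\end{theorem}
\begin{proof}
We view $G$ as a symmetric space for $G\times G$. The involution attached to $g\in G$ is $\theta_g(a,b)=(gbg^{-1},g^{-1}ag)$.

\textbf{Step 1: $\Irr_\Psi$ is a union of Bernstein components.}
By (Y3), it is enough to show that $\Irr_\Psi=\Irr_{\Psi'}$ whenever these sets meet. Suppose that an irreducible representation contains both $\hat\phi_x$ and $\hat\phi'_{x'}$. Then some $g\in G$ intertwines the two characters. That is, $\hat\phi_x\boxtimes(\hat\phi'_{x'})^{-1}$ is trivial on the $\theta_g$-fixed elements of its domain.

Insert repetitions so that $\Psi$ and $\Psi'$ have the same depths. Then $\Psi\times\overline{\Psi'}$ is a datum for $\bG\times\bG$. By Lemma~\ref{lem:key}, some $\theta_{g'}$ is compatible with it. This says that $\Psi$ and the $g'$-conjugate of $\Psi'$ have the same groups and the same character on $Z^0_{0+}$. By Lemma~\ref{lem:zeta}, they have the same characters $\hat\phi_y$ for all $y$. Hence $\Irr_\Psi=\Irr_{\Psi'}$.

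It follows that the representations $P_z=\ind_{J_z}^G\Omega_z$, for $z\in\cB^0$, are finitely generated projective objects that generate $\Rep_\Psi(G)$. In the same way, the representations $P_z^0=\ind_{U_z}^{G^0}\C$ generate $\Rep_0(G^0)$. They represent the functors $R_z$ and $R_z^0$. Let $1_z\in R_z(P_z)$ and $1_z^0\in R_z^0(P_z^0)$ correspond to the identity maps.

\textbf{Step 2: The group case.}
Apply Proposition~\ref{prop:main} to the space $X=G$ and the datum $\Psi\times\overline\Psi$, with Weil representation $\Omega\otimes\overline\Omega$. By Lemma~\ref{lem:aut}(2), $X^0=G^0$. At the identity element, the Lagrangian is the diagonal. Its line of invariant forms is spanned by the inner product $\Omega\otimes\overline\Omega\to\C$, which is fixed by the diagonal copy of $G^0$. So $\cL^0$ is trivial.

We have $\Hom_{J_z}(\overline\Omega_z,C_c^\infty(G))\cong P_z$, where $J_z$ acts by right translation. So if we restrict to compact supports and fix the second point $z$, we obtain an isomorphism of systems
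\[
\alpha_z:R(P_z)\to R^0(P_z^0).
\]
The element $1_z$ is supported on $J_z$. By Proposition~\ref{prop:main}(1), its image is supported on $U_z$. After rescaling we have $\alpha_z(1_z)=1_z^0$.

\textbf{Step 3: Comparison of Hecke operators.}
Let $\cC$ be the linear category whose objects are the points of $\cB^0$, and in which $\cC(z,x)$ is the space of natural transformations $R_z\to R_x$. Evaluation at $1_z$ identifies $\cC(z,x)$ with $R_x(P_z)$. Define $\cC^0$ in the same way from $R^0$.

By a \emph{word} we mean a formal linear combination of composites of the maps $g$, $i_{xy}$ and $e_{yx}$. A word $w$ from $z$ to $x$ defines a morphism in each category. Since $\alpha_z$ is an isomorphism of systems,
\begin{equation}\label{eq:word}
\alpha_z(w\,1_z)=w\,1_z^0.
\end{equation}
The space $\cC^0(z,x)$ is spanned by the operators $e_{U_x}g$ with $g\in G^0$. Each of them is a word: subdivide the segment from $gz$ to $x$ and apply \eqref{eq:convex} in $G^0$. As $\alpha_z$ is bijective, \eqref{eq:word} shows that every morphism of $\cC$ is also a word. It also shows that a word vanishes in $\cC$ exactly when it vanishes in $\cC^0$. We obtain an isomorphism $\cC\cong\cC^0$ that is the identity on words.

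By Morita theory for generating families of finitely generated projectives, $R$ is an equivalence from $\Rep_\Psi(G)$ to the category of linear functors from $\cC$ to vector spaces. The same holds for $R^0$, $\Rep_0(G^0)$ and $\cC^0$. This gives the equivalence. An isomorphism of systems commutes with all words, so it is an isomorphism of such functors. This proves the last assertion.
\end{proof}

\subsection{Multiplicities}

Let $\xi_j=g_jH$, for $1\le j\le n$, represent the $G^0$-orbits in $X^0$; these are described in Lemma~\ref{lem:orbits}(1). Put $\theta_j=g_j.\theta$ and $H_j=(G^0)^{\theta_j}$. Let $\eta_j$ be the character by which $H_j$ acts on the line $D_{\theta_j}$. The fiber of $\cL^0$ at $\xi_j$ is the tame character
\begin{equation}\label{eq:chij}
\chi_j(h)=\eta_j(h)\,\chi(g_j^{-1}hg_j).
\end{equation}
If $\chi$ is unitary, then so is $\chi_j$, by Proposition~\ref{prop:main}(2).

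\begin{theorem}\label{thm:reduction}
There is an isomorphism
\[
\big(C^\infty(G/H,\chi)_\Psi\big)^0\cong\bigoplus_{j=1}^nC^\infty(G^0/H_j,\chi_j)_0.
\]
It restricts to an isomorphism between the subrepresentations of compactly supported sections and, for unitary $\chi$, between those of square-integrable sections. For $\pi\in\Rep_\Psi(G)$ and $i\geq0$,
\[
\Ext^i_H(\pi,\chi)\cong\bigoplus_{j=1}^n\Ext^i_{H_j}(\pi^0,\chi_j).
\]
\end{theorem}
\begin{proof}
The isomorphism follows from Proposition~\ref{prop:main} and Theorem~\ref{thm:equiv}. By parts (1) and (2) of that proposition, it matches the subsystems of compactly supported sections, and those of square-integrable sections. The categories $\Rep_\Psi(G)$ and $\Rep_0(G^0)$ are direct factors, so $\Ext$ groups may be computed in them. The last assertion now follows from \eqref{eq:shapiro}, applied to $G$ and to $G^0$.
\end{proof}

\begin{theorem}\label{thm:formula}
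For $\pi\in\Rep_\Psi(G)$ and $i\ge0$,
\[
\Ext^i_H(\pi,\chi)\cong\bigoplus_{j=1}^nH^i\big(C^\bullet(\Sigma^{\theta_j},\pi^0)\big),
\]
where the $j$-th complex is formed for $(G^0,\theta_j,\chi_j)$. Its coefficient spaces are
\[
(\pi^0)^{U_x}\cong\Hom_{J_x}(\kappa_x,\pi).
\]
\end{theorem}
\begin{proof}
Combine Theorem~\ref{thm:reduction} with Proposition~\ref{prop:finite}. The description of the coefficient spaces is part of Theorem~\ref{thm:equiv}.
\end{proof}

\subsection{Discrete series and the Plancherel decomposition}\label{ss:discrete}

\begin{proof}[Proof of Theorem~\ref{C}]
By Theorem~\ref{thm:reduction}, embeddings $T:\pi\to C^\infty(X,\cL)$ correspond to embeddings $T^0:\pi^0\to C^\infty(X^0,\cL^0)$. Choose $x$ and a nonzero element $f\in R_x(\pi)\cong(\pi^0)^{U_x}$. Then $(T\circ f)^0=T^0(f)$. As $\pi$ and $\pi^0$ are irreducible, conditions of support or integrability on the images of $T$ and $T^0$ can be tested on these elements.

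The lattice $Z_1$ of \S\ref{ss:conv}\eqref{it:center} is central in $G$, so it acts on $\Omega$ by a unitary character. Hence it acts unitarily on $\pi$ if and only if it does so on $\pi^0$. The bijection $U_x\xi\mapsto J_x\xi$ of Lemma~\ref{lem:orbits}(2) commutes with the free actions of $Z_1$. By Proposition~\ref{prop:main}, the image of $T$ is compactly supported modulo $Z_1$ if and only if the image of $T^0$ is. The same holds for square-integrability modulo $Z_1$.

Each condition holds for $T^0$ exactly when it holds for all its components $T_j:\pi^0\to C^\infty(G^0/H_j,\chi_j)$. Let $Z_1^0\supseteq Z_1$ be the lattice attached in the same way to $(\bG^0,\theta_j)$. It acts on $\pi^0$ by a character, and it acts freely on $U_x\backslash G^0/H_j$. So a nonzero $T_j$ can satisfy either condition only if $Z_1^0/Z_1$ is finite, that is, only if $\bG^0$ is $\theta_j$-elliptic. In that case the conditions modulo $Z_1$ and modulo $Z_1^0$ coincide. This proves (1) and (2).

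For (3), write
\[
L^2(X,\cL)=\int^\oplus\pi^{\oplus m(\pi)}\,d\mu(\pi).
\]
Applying $R_x$ decomposes the Hilbert space $R_x(L^2(X,\cL))$ under the Hecke algebra $\cC(x,x)$, which acts by an algebra of operators closed under adjoints. The nonzero spaces $R_x(\pi)$ are pairwise non-isomorphic finite-dimensional simple modules. The same applies to $L^2(X^0,\cL^0)^{U_x}$ and $\cC^0(x,x)$.

By Proposition~\ref{prop:main}(2), the map $f\mapsto f^0$ is a unitary isomorphism between these two Hilbert spaces. It intertwines the actions of $\cC(x,x)\cong\cC^0(x,x)$, and under this isomorphism of algebras $R_x(\pi)$ corresponds to $(\pi^0)^{U_x}$. By the uniqueness of direct integral decompositions, the measure classes and the multiplicities correspond on the set where $R_x(\pi)\neq0$. These sets cover $\Irr_\Psi$ as $x$ runs over finitely many points, one above each vertex of an alcove of $G^0$.
\end{proof}

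\end{document}
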